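\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\eps\varepsilon
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hydrodynamic limit without explicit invariant measures]{Hydrodynamic limit
and cross diffusion without explicit invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The hydrodynamic limit is proved for a class of conservative lattice particle systems
whose invariant measures are not known. The particles perform symmetric jumps with
rates that depend on the surrounding configuration, and the number of particles per
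site stays of order one. Neither reversibility nor attractiveness nor a compatibility
relation between the rates is required. The deviation of the rates from those of
independent random walks has to satisfy an explicit Lipschitz bound, which does not
depend on the scaling parameter. The result covers any number of species in three or
more dimensions and a single species in every dimension. The translation-invariant
stationary states are classified, and they determine the limiting cross-diffusion
system.
\end{abstract}

\maketitle

\section{Introduction}

A hydrodynamic limit describes a large particle system by a partial differential
equation for its conserved densities. If each particle interacts with only a few
others, the coefficients of this equation are averages with respect to the invariant
measures of the microscopic dynamics. The general methods for diffusive limits start
from an explicit family of such measures \cite{KiLa99,Spo91}. However, explicit
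invariant measures come from algebraic identities between the jump rates, and an
arbitrarily small change of the rates destroys these identities. It is a long-standing
problem to prove diffusive behavior without them.

In this paper, we solve this problem for random walks with configuration-dependent
jump rates, provided that the interaction is bounded by a fixed fraction of the free
diffusivity and that $d\ge3$ or $n=1$. The limit is the $n$-species system
\begin{equation}\label{1.cds}
  \pa_t u_i=\Delta\Phi_i(u)\quad\mbox{in }\T^d,\ t>0,\qquad
  u_i(0)=u_i^0,\quad i=1,\ldots,n,
\end{equation}
where $\T^d=\R^d/\Z^d$. The construction of the function $\Phi$ is part of the problem.

\subsection{Setting of the problem}

A configuration is an element $\xi$ of $\Omega=\N_0^{\Z^d\times\{1,\ldots,n\}}$. For
$z=(x,i)$, the number $\xi(z)$ counts the particles of species $i$ at $x$, and we set
$\xi(x)=(\xi(x,1),\ldots,\xi(x,n))$. We write $z'\sim z$ if $z'=(x',i)$ with
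$|x'-x|=1$. Furthermore, $\delta_z$ is the configuration with a single particle at $z$,
$\xi^{zz'}=\xi-\delta_z+\delta_{z'}$, and $(\tau_x\xi)(y)=\xi(x+y)$. A function on
$\Omega$ is called local if it depends on finitely many coordinates.

One particle jumps from $z=(x,i)$ to each $z'\sim z$ with the rate
$$
  g_z(\xi)=\sigma_i\xi(z)+h_z(\xi),\qquad h_z(\xi)=h_i(\tau_x\xi),
$$
where $\sigma_i>0$ and the local function $h_i$ models the interaction. We abbreviate
$g_i=g_{(0,i)}$. The generator is
\begin{equation}\label{1.gen}
  Lf(\xi)=\sum_z\sum_{z'\sim z}g_z(\xi)\big(f(\xi^{zz'})-f(\xi)\big).
\end{equation}
Let $\T_N=(\Z/N\Z)^d$, $\Lambda=\T_N\times\{1,\ldots,n\}$, and $\Omega_N=\N_0^\Lambda$.
Local functions are evaluated on $\Omega_N$ by periodic extension. Formula \eqref{1.gen}
with $z\in\Lambda$ defines a generator $L_N$ with semigroup $P_t=e^{tL_N}$. The particle
number $|\xi|_1=\sum_{z\in\Lambda}\xi(z)$ is conserved, so each trajectory stays in a
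finite set. Our aim is the limit $N\to\infty$ for the process $\xi^N_t$ generated
by $N^2L_N$.

We call a probability measure $\mu$ on $\Omega$ a \emph{stationary state} if it is
translation invariant, $\mu(|\xi(0)|^2)<\infty$, and $\mu(Lf)=0$ for all bounded local
functions $f$. Here, $\mu(f)=\int fd\mu$. With this infinitesimal notion, we do not
need to construct the dynamics on $\Z^d$. Let $Q_m=\{0,\ldots,m-1\}^d$. By the ergodic
theorem, the limits
$$
  \bar f=\lim_{m\to\infty}\frac{1}{m^d}\sum_{x\in Q_m}f\circ\tau_x,\qquad
  \bar\xi=\lim_{m\to\infty}\frac{1}{m^d}\sum_{x\in Q_m}\xi(x)
$$
exist $\mu$-a.s.\ and in $L^2(\mu)$ for $f\in L^2(\mu)$. We say that $\mu$ \emph{has
density} $\rho\in[0,\infty)^n$ if $\bar\xi=\rho$ holds $\mu$-a.s.

The limit is performed with the help of an intermediate system. For
$\rho\in[0,\infty)^\Lambda$, let $\Pi_\rho\in\Omega_N$ have independent Poisson
coordinates with means $\rho(z)$. The intermediate system is the $L_N$-dynamics
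restarted from $\Pi_\rho$, that is, from independent particles. We first show that, on
the time scale $1/\lambda$, the process started from any $\xi$ is close to the
intermediate system if the nonlocal averages of $\xi$ and $\rho$ over the distance
$\lambda^{-1/2}$ are close. The limit $N\to\infty$ followed by $\lambda\to0$ then shows
that a stationary state is determined by its density. This closes the equations for the
densities.

\subsection{State of the art}

The entropy method \cite{GPV88} and the relative entropy method \cite{Yau91} compare the
law of the process with explicit invariant measures. For zero-range processes with
several species, where $g_i$ depends on $k=\xi(0)$ only, invariant product measures
exist under the compatibility condition
\begin{equation}\label{1.comp}
  g_i(k)g_j(k-e_i)=g_j(k)g_i(k-e_j);
\end{equation}
see \cite{EvHa03,GrSp03}. The hydrodynamic equations were studied under this condition by
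Gro{\ss}kinsky and Spohn \cite{GrSp03} and, in the diffusive scaling, by Dirr,
Stamatakis, and Zimmer \cite{DSZ17}. These are the results closest to ours.

If the dynamics is attractive, i.e.\ if it preserves the order of configurations,
coupling arguments can classify the invariant measures \cite{And82}. In one dimension,
they also give hyperbolic limits without a formula for these measures \cite{BGRS06}.
For \eqref{1.gen}, attractiveness is lost in general when the rate at $z$ depends on
another site or species. Without detailed balance, the stationary states are expected to
have long-range correlations in many cases \cite{GLMS90}. Bricmont and Kupiainen
\cite{BrKu13} proved diffusion by renormalization for a class of deterministic coupled
maps with small initial energy. For Ginzburg--Landau models, Fritz \cite{Fri89} and
Funaki and Spohn \cite{FuSp97} based the hydrodynamic limit on the stability with respect
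to the initial configuration. There the noise is additive, so the difference of two
solutions satisfies a linear parabolic equation. In our case, a discrepancy between two
configurations changes the rates of other particles and produces new discrepancies.

The invariant measures play no role if the number of interaction partners diverges.
In this regime, Chen, Daus, and J\"ungel \cite{CDJ19} derived a cross-diffusion system
with arbitrary coefficients and small data by passing through a nonlocal system for
independent particles. Further results for diffusing particles can be found in
\cite{CDHJ21,LYZ26}, and lattice models with many particles per site were treated in
\cite{BMM21,DDD19}. For the porous-medium equation, Kim and Park \cite{KiPa26} only need
that the number of partners tends to infinity. We are not aware of any hydrodynamic limit
or classification of stationary states for \eqref{1.gen} at fixed density when neither
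explicit invariant measures nor attractiveness are available.

Our starting point is the key estimate of \cite{CDJ19}: in an energy estimate for the
derivatives, the cross terms are absorbed by the diagonal diffusion under a smallness
condition, uniformly in the scaling parameter and without any entropy structure. We
apply this idea to the derivative of $P_t$ with respect to the addition of a particle.
The computation is of Bakry--\'Emery type \cite{BaEm85}; see \cite{BCDP06} for reversible
particle systems. The new point is that the terms caused by new discrepancies are
absorbed by the quadratic variation of this derivative (Lemma \ref{lem.apriori}). The
interpolation in Lemma \ref{lem.poisson} is related to a formula on the discrete cube due
to Ivanisvili, van Handel, and Volberg \cite{IHV20}. The last step combines the one-block
argument of \cite{GPV88} with the $H^{-1}$ method as in \cite{FuSp97}.

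The following notation is used. We set
$$
  D_wf(\xi)=f(\xi+\delta_w)-f(\xi),\qquad \Lip(f)=\sum_w\sup_\xi|D_wf(\xi)|.
$$
For a function $F$ on $\Omega_N$, we regard $DF(\xi)=(D_wF(\xi))_{w\in\Lambda}$ as an
element of $\R^\Lambda$. This space has the scalar product
$\langle a,b\rangle=\sum_za(z)b(z)$ and the norm $\|\cdot\|$. For $z=(x,i)$, we define
$\Delta a(z)=\sum_{z'\sim z}(a(z')-a(z))$ and $(\Sigma a)(z)=\sigma_ia(z)$, and for
$\lambda>0$,
\begin{equation}\label{1.A}
  A=\lambda-\Sigma\Delta,\qquad K=(\lambda A^{-1})^{1/2},\qquad
  \eps=\lambda\max_zA^{-1}(z,z).
\end{equation}
The operator $K$ has norm one and smoothes over the distance $\lambda^{-1/2}$.
Finally, $\sigma=\min_i\sigma_i$, and $C$ denotes constants that are independent of $N$
and $\lambda$.

\subsection{Main results}

The following two assumptions are in force in the whole paper.
\begin{itemize}
\item[(A1)] There is $R\in\N$ such that $h_i(\xi)$ depends only on $\xi(y)$ with
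$|y_1|+\cdots+|y_d|\le R$. Moreover, $h_i(\xi)=0$ if $\xi(0,i)=0$.
\item[(A2)] Either $d\ge3$ and $\beta:=1$, or $d\le2$, $n=1$, and $\beta:=R$.
It holds that
$$
  \kappa:=\sum_{i=1}^n\Lip(h_i)\le\frac{\sigma}{4\sqrt\beta}.
$$
\end{itemize}
We always take $N>2R$. The assumptions imply that
\begin{equation}\label{1.rates}
  |h_z(\xi)|\le\kappa\,\xi(z),\qquad \tfrac34\sigma\,\xi(z)\le g_z(\xi)\le C\xi(z).
\end{equation}

\begin{proposition}[Comparison with the intermediate system]\label{prop.comp}
For every $\lambda>0$, there is $N_0(\lambda)$ with the following property. Let
$N\ge N_0(\lambda)$ and let $F:\Omega_N\to\R$ satisfy $\sup_\xi\|DF(\xi)\|\le1$. Then,
for all $\xi\in\Omega_N$ and $\rho\in[0,\infty)^\Lambda$,
$$
  \bigg(\int_0^\infty2\lambda e^{-2\lambda t}
  \big|P_tF(\xi)-\E P_tF(\Pi_\rho)\big|^2dt\bigg)^{1/2}
  \le\sqrt2\Big(\|K(\xi-\rho)\|+2\sqrt{\eps|\xi|_1}\Big).
$$
\end{proposition}

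This estimate holds for every configuration and involves no invariant measure. It is the
main tool for the next two results.

\begin{theorem}[Stationary states]\label{thm.stat}
For every $\rho\in[0,\infty)^n$, there exists exactly one stationary state $\nu_\rho$
with density $\rho$. It is ergodic under translations, and every stationary state is a
mixture of the measures $\nu_\rho$. For all local functions $f$ with $\Lip(f)<\infty$,
\begin{equation}\label{1.lip}
  |\nu_\rho(f)-\nu_{\rho'}(f)|\le\sqrt2\,\Lip(f)\,|\rho-\rho'|.
\end{equation}
The function $\Phi_i(\rho):=\nu_\rho(g_i)$ satisfies
\begin{equation}\label{1.mf}
  |\Phi_i(\rho)-g_i(\rho)|\le C\kappa|\rho|^{1/2}\quad\mbox{for }\rho\in\N_0^n,
\end{equation}
where $g_i(\rho)$ is the rate in the constant configuration $\rho$ and $C$ is
independent of $\rho$.
\end{theorem}

By \eqref{1.lip} and (A2), the function $\Phi$ is Lipschitz continuous and strongly
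monotone.

\begin{theorem}[Hydrodynamic limit]\label{thm.main}
Let $u^0\in L^2(\T^d;[0,\infty)^n)$ and $T>0$. Assume that the initial configurations
satisfy, for all $\phi\in C^\infty(\T^d)$,
\begin{equation}\label{1.init}
  \sup_N\frac{\E\|\xi_0^N\|^2}{N^d}<\infty,\qquad
  \lim_{N\to\infty}\E\bigg|\frac{1}{N^d}\sum_{x\in\T_N}\phi\Big(\frac xN\Big)\xi^N_0(x)
  -\int_{\T^d}\phi u^0dy\bigg|^2=0.
\end{equation}
Then \eqref{1.cds} has a unique nonnegative distributional solution
$u\in C^0([0,T];H^{-1})\cap L^2(0,T;L^2)$, and for all $\phi\in C^\infty(\T^d)$,
\begin{equation}\label{1.conv}
  \lim_{N\to\infty}\sup_{0\le t\le T}\E\bigg|\frac{1}{N^d}\sum_{x\in\T_N}
  \phi\Big(\frac xN\Big)\xi^N_t(x)-\int_{\T^d}\phi u(t)dy\bigg|^2=0.
\end{equation}
Moreover, local equilibrium holds: for all bounded local functions $f$ and all
$\phi\in C^0([0,T]\times\T^d)$,
\begin{equation}\label{1.loc}
  \lim_{N\to\infty}\E\bigg|\int_0^T\bigg(\frac{1}{N^d}\sum_{x\in\T_N}
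  \phi\Big(t,\frac xN\Big)f(\tau_x\xi_t^N)
  -\int_{\T^d}\phi(t,y)\nu_{u(t,y)}(f)dy\bigg)dt\bigg|=0.
\end{equation}
\end{theorem}

The integral in \eqref{1.conv} is understood as a duality pairing. Deterministic initial
configurations are admissible.

\begin{remark}[Examples]\rm
Let $d\ge3$, $b>0$, and $k=\xi(0)$. The rates
$$
  g_i(k)=k_i\bigg(\sigma_i+\sum_{j=1}^n\frac{a_{ij}k_j}{b+k_1+\cdots+k_n}\bigg)
$$
are a saturated version of those in the Shigesada--Kawasaki--Teramoto model. All partial
derivatives of $k_ik_j/(b+k_1+\cdots+k_n)$ are bounded by one, so (A2) holds if
$\sum_{i,j}|a_{ij}|\le\sigma/(4n)$. The coefficients may have any sign. If, for instance,
$a_{11}=a_{22}=0$ and $\sigma_2a_{12}\neq\sigma_1a_{21}$, condition \eqref{1.comp} fails
at $k=e_1+e_2$. The cross terms in $g_i$ grow linearly, so by \eqref{1.mf} they do not
disappear in the limit. An example with one species in any dimension is
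$g_1(\xi)=\xi(0)+a\mathbf{1}_{\{\xi(0)\ge1,\ \xi(e_1)\ge1\}}$ with $|a|\le1/8$.
\end{remark}

\begin{remark}[Limitations]\rm
We do not treat several species in dimensions $d\le2$. The dimension is used only in the
discrete Sobolev inequality \eqref{a.sob}. We also need that the rate does not depend on
the direction of the jump, and we do not obtain a convergence rate in \eqref{1.conv}.
\end{remark}

Proposition \ref{prop.comp} is shown in Section \ref{sec.comp}, and the uniqueness of the
stationary states is deduced in Section \ref{sec.uniq}. Section \ref{sec.block} contains
the error estimate for block averages. The proofs of both theorems are completed in
Section \ref{sec.proof}. Two auxiliary lemmas are collected in the appendix.

\section{Comparison with the intermediate system}\label{sec.comp}

We divide the proof of Proposition \ref{prop.comp} into several lemmas. Given a function
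$G$ on $\Omega_N$, we write $v^\xi=DG(\xi)\in\R^\Lambda$. The generator $L_N$ acts on the
variable $\xi$, while $\Delta$ and $A$ act on $\R^\Lambda$.

\begin{lemma}[Commutator]\label{lem.comm}
It holds that $D(L_NG)(\xi)=L_Nv^\xi+\Sigma\Delta v^\xi+J^\xi$, where
$$
  J^\xi(w)=\sum_zD_wh_z(\xi)\,\big(\Delta v^{\xi+\delta_w-\delta_z}\big)(z),
$$
and the sum runs over all $z$ such that $z=w$ or $\xi(z)\ge1$.
\end{lemma}

\begin{proof}
For these $z$, we have
$$
  \sum_{z'\sim z}\big(G(\xi+\delta_w-\delta_z+\delta_{z'})-G(\xi+\delta_w)\big)
  =\big(\Delta v^{\xi+\delta_w-\delta_z}\big)(z).
$$
In $(L_NG)(\xi+\delta_w)$, this expression is multiplied by $g_z(\xi+\delta_w)$. In
$L_N[G(\cdot+\delta_w)](\xi)$, it is multiplied by $g_z(\xi)$. For all other $z$, both
rates vanish. We subtract the two sums and use
$D_wg_z=\sigma_i\mathbf{1}_{\{z=w\}}+D_wh_z$ for $z=(x,i)$.
\end{proof}

The matrix $(\sup_\xi|D_wh_z(\xi)|)_{w,z\in\Lambda}$ has row and column sums at most
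$\kappa$. Hence, its norm is at most $\kappa$ both in $\ell^\infty(\Lambda)$ and in
$\ell^2(\Lambda)$. The first of these bounds gives a rough estimate, which is needed in
Section \ref{sec.uniq}.

\begin{lemma}[Estimate for bounded times]\label{lem.rough}
For all $F:\Omega_N\to\R$ and $t\ge0$,
$$
  \sup_{w,\xi}|D_wP_tF(\xi)|\le e^{Ct}\sup_{w,\xi}|D_wF(\xi)|.
$$
\end{lemma}

\begin{proof}
Fix $p\in\N_0$ and let $a(t)$ be the maximum of $|D_wP_tF(\xi)|$ over $w\in\Lambda$ and
$|\xi|_1=p$. By Lemma \ref{lem.comm}, $v=DP_tF$ solves $\pa_tv=L_Nv+\Sigma\Delta v+J$.
The configurations $\xi+\delta_w-\delta_z$ also have $p$ particles, so the last two terms
are bounded by $Ca(t)$. Duhamel's formula gives $a(t)\le a(0)+C\int_0^ta(s)ds$ with $C$
independent of $p$, and we apply Gronwall's lemma.
\end{proof}

The next estimate does not deteriorate in time.

\begin{lemma}[A priori estimate]\label{lem.apriori}
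Let $N\ge N_0(\lambda)$ as in Lemma \ref{lem.sob}, $\sup_\xi\|DF(\xi)\|\le1$, and let
$\varphi:[0,\infty)\to\R$ be continuous with compact support. Set
$$
  G_t=\int_t^\infty e^{-\lambda(s-t)}\varphi(s)P_{s-t}Fds.
$$
Then $\langle DG_0(\xi),A\,DG_0(\xi)\rangle\le\int_0^\infty\varphi^2dt$ for all
$\xi\in\Omega_N$.
\end{lemma}

\begin{proof}
We have $(\pa_t+L_N)G_t=\lambda G_t-\varphi(t)F$. By Lemma \ref{lem.comm}, the derivative
$v=DG_t$ solves
$$
  (\pa_t+L_N)v=Av-J-\varphi DF.
$$
Fix $t$ and $\xi$. If $\xi(z)\ge1$ and $z'\sim z$, let $q_{zz'}=v^{\xi^{zz'}}-v^\xi\in
\R^\Lambda$ be the change of $v$ in the jump from $z$ to $z'$. The energy
$\Gamma=\langle v,Av\rangle$ satisfies
\begin{equation}\label{2.energy}
\begin{aligned}
  (\pa_t+L_N)\Gamma&=2\|Av\|^2-2\langle Av,J+\varphi DF\rangle+S,\\
  S&:=\sum_z\sum_{z'\sim z}g_z(\xi)\langle q_{zz'},Aq_{zz'}\rangle.
\end{aligned}
\end{equation}

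The cross term $J$ involves $v$ at configurations other than $\xi$. We express it by
$v^\xi$ and $q_{zz'}$. If $\xi(z)\ge1$, then
$$
  q_{zz'}(w)-q_{zz'}(z)
  =\big(G_t(\xi^{zz'}+\delta_w)-G_t(\xi+\delta_w)\big)
  -\big(G_t(\xi+\delta_{z'})-G_t(\xi+\delta_z)\big).
$$
Summation over $z'\sim z$ yields the identity
\begin{equation}\label{2.key}
  \big(\Delta v^{\xi+\delta_w-\delta_z}\big)(z)
  =\Delta v^\xi(z)+\sum_{z'\sim z}\big(q_{zz'}(w)-q_{zz'}(z)\big).
\end{equation}
Define $b(z)\ge0$ by
$$
  b(z)^2=\frac{4\beta}{\sigma}\sum_{z'\sim z}\langle q_{zz'},Aq_{zz'}\rangle
  \quad\mbox{if }\xi(z)\ge1,\qquad b(z)=0\quad\mbox{otherwise}.
$$
If $D_wh_z(\xi)\neq0$, the Cauchy--Schwarz inequality and \eqref{a.sob} show that the sum
in \eqref{2.key} has modulus at most $b(z)$. The only possible term of $J^\xi(w)$ with
$\xi(z)=0$ is the one with $z=w$, and it equals $D_wh_w(\xi)\Delta v^\xi(w)$. Therefore,
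$$
  |J^\xi(w)|\le\sum_z|D_wh_z(\xi)|\big(|\Delta v^\xi(z)|+b(z)\big),\qquad
  \|J\|\le\kappa\big(\|\Delta v\|+\|b\|\big).
$$
We have $\|\Delta v\|\le\|Av\|/\sigma$, and \eqref{1.rates} gives
$\|b\|^2\le16\beta S/(3\sigma^2)$. It follows from (A2) that
$\|J\|\le\frac14\|Av\|+\sqrt{S/3}$, and by Young's inequality,
$$
  2|\langle Av,J\rangle|\le\Big(\frac12+\frac13\Big)\|Av\|^2+S.
$$
Thus, the cross term is absorbed in \eqref{2.energy}:
$$
  (\pa_t+L_N)\Gamma\ge\|Av\|^2-2|\varphi|\,\|Av\|\ge-\varphi^2.
$$
This means that $(d/dt)P_t\Gamma_t\ge-\varphi(t)^2$. Since $\Gamma_t=0$ for large $t$, an
integration in time proves the lemma.
\end{proof}

Lemma \ref{lem.apriori} controls the addition of one particle. To compare configurations
that differ everywhere, we also have to remove particles. A random thinning allows us to
express removals by additions.

\begin{lemma}[Replacement by independent particles]\label{lem.poisson}
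Let $G:\Omega_N\to\R$ satisfy $\langle DG,A\,DG\rangle\le1$ on $\Omega_N$. Then, for all
$\xi\in\Omega_N$ and $\rho\in[0,\infty)^\Lambda$,
$$
  \sqrt\lambda\,|G(\xi)-\E G(\Pi_\rho)|\le\|K(\xi-\rho)\|+\frac\pi2\sqrt{\eps|\xi|_1}.
$$
\end{lemma}

\begin{proof}
As $A\ge\lambda$, the function $G$ grows at most linearly. For $\theta\in[0,1]$, let
$Y_\theta(z)$ be binomial with parameters $\xi(z)$ and $\theta$. We take these variables
independent of each other and of $\Pi_{\theta\rho}$ and set
$\zeta_\theta=\xi-Y_\theta+\Pi_{\theta\rho}$. Then $\zeta_0=\xi$ and $\zeta_1=\Pi_\rho$.

A Poisson variable $X$ with mean $\theta r$ and a binomial variable $Y$ with parameters
$k$ and $\theta\in(0,1)$ satisfy, for $\chi$ of linear growth,
$$
  \frac{d}{d\theta}\E\chi(X)=r\,\E\big(\chi(X+1)-\chi(X)\big),\qquad
  \frac{d}{d\theta}\E\chi(Y)=\frac1\theta\,\E\big[Y\big(\chi(Y)-\chi(Y-1)\big)\big].
$$
Indeed, for $k\ge1$, both sides of the second identity equal
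$k\,\E(\chi(Y'+1)-\chi(Y'))$, where $Y'$ is binomial with parameters $k-1$ and $\theta$.
Applying these identities in each coordinate, we find that
$$
  \frac{d}{d\theta}\E G(\zeta_\theta)
  =\E\big\langle\rho-\theta^{-1}Y_\theta,DG(\zeta_\theta)\big\rangle.
$$
By assumption, $\sqrt\lambda\,|\langle a,DG\rangle|\le\|Ka\|$ for all $a\in\R^\Lambda$.
The coordinates of $\xi-\theta^{-1}Y_\theta$ are independent and centered with variances
$\xi(z)(1-\theta)/\theta$, and the diagonal entries of $K^2$ are at most $\eps$. Hence,
$$
  \sqrt\lambda\,\bigg|\frac{d}{d\theta}\E G(\zeta_\theta)\bigg|
  \le\|K(\xi-\rho)\|+\bigg(\eps|\xi|_1\frac{1-\theta}{\theta}\bigg)^{1/2}.
$$
It remains to integrate and to use $\int_0^1\sqrt{(1-\theta)/\theta}\,d\theta=\pi/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.comp}]
Let $\varphi$ be continuous with compact support and $\int_0^\infty\varphi^2dt\le1$. We
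apply Lemma \ref{lem.poisson} to the function $G_0$ from Lemma \ref{lem.apriori}. Since
$|P_tF(\zeta)|\le|F(0)|+|\zeta|_1$, Fubini's theorem gives
$$
  \bigg|\int_0^\infty\sqrt\lambda\,e^{-\lambda t}
  \big(P_tF(\xi)-\E P_tF(\Pi_\rho)\big)\varphi(t)dt\bigg|
  \le\|K(\xi-\rho)\|+2\sqrt{\eps|\xi|_1}.
$$
The result follows by taking the supremum over $\varphi$.
\end{proof}

\section{Uniqueness of the stationary states}\label{sec.uniq}

\begin{lemma}[Stability with respect to the density]\label{lem.uniq}
Let $\mu$ and $\mu'$ be stationary states with densities $\rho$ and $\rho'$, and let
$\xi$ and $\xi'$ be independent with laws $\mu$ and $\mu'$. Then, for all bounded local
functions $f$,
$$
  \big(\E|\bar f(\xi)-\bar f(\xi')|^2\big)^{1/2}\le\sqrt2\,\Lip(f)\,|\rho-\rho'|.
$$
\end{lemma}

\begin{proof}
We identify $\T_N$ with $Q_N$. By restricting configurations to $Q_N$, every function on
$\Omega_N$ becomes a local function on $\Omega$. In this proof, $\|\xi\|$ and $|\xi|_1$
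refer to this restriction. Define $F=N^{-d}\sum_{x\in\T_N}f\circ\tau_x$ on $\Omega_N$.
Then
$$
  \|DF\|\le N^{-d/2}\Lip(f),\qquad |D_wF|+|D_w(F^2)|\le CN^{-d}.
$$
Only $O(N^{d-1})$ terms of $F$ are affected by the periodic extension. Hence,
$F\to\bar f$ in $L^2(\mu)$ and in $L^2(\mu')$ as $N\to\infty$.

{\em Step 1: the limit $N\to\infty$ for fixed $t$.} Let $\Psi=F$ or $\Psi=F^2$. The
function $P_s\Psi$ is bounded and local, so $\mu(LP_s\Psi)=0$ and
$$
  \mu(P_t\Psi)-\mu(\Psi)=\int_0^t\mu\big((L_N-L)P_s\Psi\big)ds.
$$
The two generators differ only in the $O(N^{d-1})$ jumps that start within distance $R+1$
of the boundary of $Q_N$. The rate of each jump has a bounded $\mu$-expectation, and by
Lemma \ref{lem.rough}, the jump changes $P_s\Psi$ by at most $C(t)N^{-d}$. We infer that
$|\mu(P_t\Psi)-\mu(\Psi)|\le C(t)/N$. Furthermore, by the same lemma, \eqref{1.rates},
and the conservation of particles,
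\begin{align*}
  0\le\big(P_t(F^2)-(P_tF)^2\big)(\xi)
  &=\int_0^tP_s\Big(L_N\big((P_{t-s}F)^2\big)-2P_{t-s}F\,L_NP_{t-s}F\Big)(\xi)ds\\
  &\le C(t)N^{-2d}|\xi|_1.
\end{align*}
Consequently, the first two moments of $P_tF$ under $\mu$ converge to those of $\bar f$.
The same is true for $\mu'$. By independence and bounded convergence, for every
$\lambda>0$,
$$
  \E|\bar f(\xi)-\bar f(\xi')|^2=\lim_{N\to\infty}\E\int_0^\infty
  2\lambda e^{-2\lambda t}|P_tF(\xi)-P_tF(\xi')|^2dt.
$$

{\em Step 2: the limit $\lambda\to0$.} We apply Proposition \ref{prop.comp} to $\xi$ and
to $\xi'$, both times with the constant intensity $\rho$. As
$\|K(\xi'-\rho)\|\le\|K(\xi'-\rho')\|+N^{d/2}|\rho-\rho'|$, this gives
$$
  \big(\E|\bar f(\xi)-\bar f(\xi')|^2\big)^{1/2}
  \le\sqrt2\,\Lip(f)\Big(|\rho-\rho'|+\liminf_{N\to\infty}\big(r+r'+C\sqrt\eps\big)\Big),
$$
where $r^2=N^{-d}\E\|K(\xi-\rho)\|^2$ and $(r')^2=N^{-d}\E\|K(\xi'-\rho')\|^2$.

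Let $N$ be a multiple of $m$. We divide $Q_N$ into translates of $Q_m$ and denote by
$\pi_m$ the orthogonal projection that averages each species over each of these cubes.
By the Poincar\'e inequality on $Q_m$,
$$
  \|(1-\pi_m)Ka\|^2\le C(m)\langle Ka,-\Delta Ka\rangle\le C(m)\lambda\|a\|^2.
$$
The adjoint $K(1-\pi_m)$ satisfies the same bound. Thus,
$\|K(\xi-\rho)\|\le\|\pi_m\xi-\rho\|+C(m)\sqrt\lambda\|\xi\|$, and by translation
invariance,
$$
  r\le\mu\bigg(\Big|\frac{1}{m^d}\sum_{x\in Q_m}\xi(x)-\rho\Big|^2\bigg)^{1/2}
  +C(m)\sqrt\lambda.
$$
The term $r'$ is estimated in the same way. We let $N\to\infty$, then $\lambda\to0$, and
finally $m\to\infty$. By Lemma \ref{lem.sob} and the ergodic theorem, $\eps$, $r$, and
$r'$ vanish in this limit.
\end{proof}

Let $\mathcal D\subset[0,\infty)^n$ be the set of all densities of stationary states.
Lemma \ref{lem.uniq} with $\mu=\mu'$ shows that $\bar f$ is a.s.\ constant for every
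bounded local $f$. Hence, a stationary state that has a density is ergodic. The choice
$\rho=\rho'$ shows that there is only one such state $\nu_\rho$ for each
$\rho\in\mathcal D$. Finally, \eqref{1.lip} holds on $\mathcal D$, first for bounded $f$
and then, by truncation, for all local $f$ with $\Lip(f)<\infty$.

\begin{lemma}[Decomposition]\label{lem.mix}
Let $\mu$ be a stationary state. Then $\bar\xi\in\mathcal D$ holds $\mu$-a.s., and the
conditional law of $\xi$ given $\bar\xi$ is $\nu_{\bar\xi}$. In particular,
$\bar f=\nu_{\bar\xi}(f)$ holds $\mu$-a.s.\ for all local $f$ with $\Lip(f)<\infty$.
\end{lemma}

\begin{proof}
Let $f$ be bounded and local, let $\chi:\R^n\to\R$ be bounded and Lipschitz continuous,
and set $\chi_m=\chi(m^{-d}\sum_{x\in Q_m}\xi(x))$. Only the $O(m^{d-1})$ jumps across
the boundary of $Q_m$ change $\chi_m$, each of them by $O(m^{-d})$. Hence,
$$
  0=\mu(L(\chi_mf))=\mu(\chi_mLf)+O(1/m),
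$$
and the limit $m\to\infty$ gives $\mu(\chi(\bar\xi)Lf)=0$.

Let $\mu_\rho$ be a regular conditional law given $\bar\xi=\rho$. Since $\bar\xi$ is
translation invariant, for almost every $\rho$ the measure $\mu_\rho$ is translation
invariant, has finite second moments, and is concentrated on $\{\bar\xi=\rho\}$. Moreover,
for almost every $\rho$, we have $\mu_\rho(Lf)=0$ for the countably many indicator
functions $f$ that prescribe finitely many coordinates. By \eqref{1.rates} and dominated
convergence, this extends to all bounded local $f$. Thus, $\mu_\rho$ is a stationary
state with density $\rho$. The last statement follows from the ergodicity of $\nu_\rho$.
\end{proof}

\section{Error estimate for the block averages}\label{sec.block}

We do not know yet that every density belongs to $\mathcal D$. The function
$H_i(\rho)=\nu_\rho(h_i)$ defines a map $H:\mathcal D\to\R^n$ with Lipschitz constant at
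most $\sqrt2\kappa\le\sigma/2$. The empty configuration shows that $0\in\mathcal D$ and
$H(0)=0$. By Kirszbraun's theorem, $H$ extends to $\R^n$ with the same Lipschitz
constant. We fix such an extension and set
\begin{equation}\label{4.Phi}
  \Phi_i(\rho)=\sigma_i\rho_i+H_i(\rho)\quad\mbox{for }\rho\in\R^n.
\end{equation}
On $\mathcal D$, this agrees with the definition in Theorem \ref{thm.stat}.

For $a,b\in\R^\Lambda$, we introduce $(a,b)_N=N^{-d}\langle a,b\rangle$, the norms
$$
  \|a\|_N^2=(a,a)_N,\qquad \|a\|_*^2=\big(a,(1-N^2\Delta)^{-1}a\big)_N,
$$
and the block average $B_ma(x)=m^{-d}\sum_{y\in Q_m}a(x+y)$. We regard $g(\xi)=(g_z(\xi))_z$
and $h(\xi)=(h_z(\xi))_z$ as elements of $\R^\Lambda$. For
$k\in\Z^d\cap(-N/2,N/2]^d$, let $\widehat a(k)=N^{-d}\sum_xa(x)e^{-2\pi\mathrm{i}k\cdot x/N}$.
Then
\begin{equation}\label{4.fourier}
  \|a\|_*^2=\sum_k\frac{|\widehat a(k)|^2}{1+\omega_N(k)},\qquad
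  \omega_N(k)=4N^2\sum_{j=1}^d\sin^2\frac{\pi k_j}{N}\ge16|k|^2.
\end{equation}
For fixed $k$ and $m$, we have $\omega_N(k)\to4\pi^2|k|^2$ as $N\to\infty$, and the
Fourier multiplier of $B_m$ at $k$ tends to one. In this section, we assume
\eqref{1.init}.

\begin{lemma}[Energy estimate]\label{lem.energy}
Let $\rho,\psi:[0,T]\to\R^\Lambda$ be deterministic, with $\psi$ square integrable, $\rho$
absolutely continuous, and $\pa_t\rho=N^2\Delta\psi$. Set $Z=B_m\xi^N-\rho$ and
$Y=B_mg(\xi^N)-\psi$. Assume that
\begin{equation}\label{4.hyp}
  \|Y-\Sigma Z\|_N\le\frac\sigma2\|Z\|_N+e
\end{equation}
for some process $e\ge0$. Then
$$
  \sup_{0\le t\le T}\E\|Z_t\|_*^2+\int_0^T\E\|Z_t\|_N^2dt
  \le C\bigg(\E\|Z_0\|_*^2+\int_0^T\E e_t^2dt+\frac{\E|\xi_0^N|_1}{m^dN^d}\bigg),
$$
where $C$ depends only on $T$ and $\sigma_1,\ldots,\sigma_n$.
\end{lemma}

\begin{proof}
Since $L_N\xi=\Delta g(\xi)$, the drift of $Z$ is $N^2\Delta Y$. Dynkin's formula gives
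$$
  \frac{d}{dt}\E\|Z\|_*^2=-2\E(Z,Y)_N+2\E\big((1-N^2\Delta)^{-1}Z,Y\big)_N+\E I,
$$
where $I=N^2\sum_zg_z(\xi^N)\sum_{z'\sim z}\|B_m(\delta_{z'}-\delta_z)\|_*^2$. By
\eqref{4.fourier},
$$
  N^2\sum_{z'\sim z}\|B_m(\delta_{z'}-\delta_z)\|_*^2
  =\sum_k\frac{2\omega_N(k)}{1+\omega_N(k)}\big|\widehat{B_m\delta_z}(k)\big|^2
  \le2\|B_m\delta_z\|_N^2=\frac{2}{m^dN^d}.
$$
Hence, $I\le Cm^{-d}N^{-d}|\xi_0^N|_1$. Assumption \eqref{4.hyp} implies that
$$
  -2(Z,Y)_N\le-\sigma\|Z\|_N^2+2e\|Z\|_N,\qquad \|Y\|_N\le C\|Z\|_N+e.
$$
Using $\|(1-N^2\Delta)^{-1}Z\|_N\le\|Z\|_*$ and Young's inequality, we arrive at
$$
  \frac{d}{dt}\E\|Z\|_*^2+\frac\sigma2\E\|Z\|_N^2\le C\E\|Z\|_*^2+C\E e^2+\E I,
$$
and Gronwall's lemma finishes the proof.
\end{proof}

Let $\mu_N$ be the law of the periodic extension of $\tau_x\xi_t^N$, averaged over
$x\in\T_N$ and $t\in[0,T]$.

\begin{lemma}[Limit points]\label{lem.limit}
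The sequence $(\mu_N)$ is tight on $\Omega$, and each limit point is a stationary state.
\end{lemma}

\begin{proof}
By \eqref{1.rates}, Lemma \ref{lem.energy} applies with $m=1$ and $\rho=\psi=0$, $e=0$. It
shows that $\mu_N(|\xi(0)|^2)\le C$. As $\mu_N$ is translation invariant, the sequence is
tight, and its limit points are translation invariant with finite second moments. Let $f$
be bounded and local. For large $N$, Dynkin's formula gives
$|\mu_N(Lf)|\le2\sup|f|/(TN^2)$. The local function $Lf$ grows at most linearly and is
therefore uniformly integrable. Thus, we can pass to the limit.
\end{proof}

Let $u$ be the solution to \eqref{1.cds} with $\Phi$ given by \eqref{4.Phi}; see Lemma
\ref{lem.pde}. A superscript $M$ denotes the truncation of a Fourier series on $\T^d$ to
the modes $|k|\le M$.

\begin{lemma}[Error estimate]\label{lem.error}
Let $Z_t(x)=B_m\xi_t^N(x)-u^M(t,x/N)$. Along every subsequence for which $(\mu_N)$
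converges,
$$
  \lim_{M\to\infty}\limsup_{m\to\infty}\limsup_{N\to\infty}
  \bigg(\sup_{0\le t\le T}\E\|Z_t\|_*^2+\int_0^T\E\|Z_t\|_N^2dt\bigg)=0.
$$
\end{lemma}

\begin{proof}
Let $\mu$ be the limit of $(\mu_N)$ and let $N>2M$. We set $\rho(t,x)=u^M(t,x/N)$. Let
$\psi$ be the lattice function whose Fourier coefficients are those of $\Phi(u)^M$,
multiplied by $4\pi^2|k|^2/\omega_N(k)$ for $k\neq0$. Then $\pa_t\rho=N^2\Delta\psi$, and
in the notation of Lemma \ref{lem.energy},
$$
  Y-\Sigma Z=\big(B_mh-H(\rho)\big)+\big(\Phi(\rho)-\psi\big).
$$
Since $u\in C^0([0,T];H^{-1})$, the number $M'=4\sup|u^M|$ is finite. We claim that, at
every $x\in\T_N$,
\begin{equation}\label{4.point}
  |B_mh-H(\rho)|\le\frac\sigma2|Z|+E_m,\qquad
  E_m:=|B_mh-H(B_m\xi)|\,\mathbf{1}_{\{|B_m\xi|\le M'\}}.
\end{equation}
If $|B_m\xi|\le M'$, this follows from the Lipschitz bound for $H$. Otherwise,
$|Z|\ge3|\rho|$, and \eqref{1.rates} gives
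$$
  |B_mh-H(\rho)|\le\frac\sigma4|B_m\xi|+\frac\sigma2|\rho|
  \le\frac\sigma4|Z|+\frac{3\sigma}{4}|\rho|\le\frac\sigma2|Z|.
$$
This proves \eqref{4.point}. Thus, \eqref{4.hyp} holds with
$e=\|E_m\|_N+\|\Phi(\rho)-\psi\|_N$. We estimate the terms in Lemma \ref{lem.energy} one
by one.

The value $E_m(0)$ is a local function of $\xi$, bounded uniformly in $m$. Therefore,
$$
  \int_0^T\E\|E_m\|_N^2dt=T\mu_N\big(E_m(0)^2\big)\to T\mu\big(E_m(0)^2\big)
  \quad\mbox{as }N\to\infty.
$$
By Lemmas \ref{lem.limit} and \ref{lem.mix}, we have $\bar h_i=H_i(\bar\xi)$ $\mu$-a.s.
Hence, $E_m(0)\to0$ $\mu$-a.s., and the right-hand side vanishes as $m\to\infty$.

Next, the convergence of Riemann sums and dominated convergence in $t$ show that
$$
  \lim_{N\to\infty}\int_0^T\|\Phi(\rho)-\psi\|_N^2dt
  =\|\Phi(u^M)-\Phi(u)^M\|_{L^2(0,T;L^2)}^2.
$$
This tends to zero as $M\to\infty$, since $\Phi$ is Lipschitz continuous.

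Finally, by \eqref{1.init}, the modes $|k|\le M$ of $Z_0$ converge to zero in mean square.
By \eqref{4.fourier}, the other modes contribute at most $M^{-2}\E\|\xi_0^N\|_N^2$. Hence,
\begin{equation}\label{4.init}
  \limsup_{N\to\infty}\E\|Z_0\|_*^2\le CM^{-2}.
\end{equation}
The last term in Lemma \ref{lem.energy} is bounded by $Cm^{-d}$, which ends the proof.
\end{proof}

\section{Proof of Theorems \ref{thm.stat} and \ref{thm.main}}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm.stat}]
In view of Section \ref{sec.uniq}, it remains to show $\mathcal D=[0,\infty)^n$ and
\eqref{1.mf}. Let $\rho\in[0,\infty)^n$, $T=1$, and $\xi_0^N=\Pi_\rho$. Then
\eqref{1.init} holds with $u^0=\rho$, and $u=u^M=\rho$ is the solution to \eqref{1.cds}.
By Lemma \ref{lem.limit}, a subsequence of $(\mu_N)$ converges to a stationary state
$\mu$. The ergodic theorem, lower semicontinuity, and Lemma \ref{lem.error} give
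$$
  \mu\big(|\bar\xi-\rho|^2\big)=\lim_{m\to\infty}\mu\big(|B_m\xi(0)-\rho|^2\big)
  \le\limsup_{m\to\infty}\limsup_{N\to\infty}\int_0^1\E\|Z_t\|_N^2dt=0.
$$
Thus, $\rho\in\mathcal D$ and $\mu=\nu_\rho$.

If $\rho\in\N_0^n$, we have $\|h(\xi)-h(\rho)\|_N\le\kappa\|\xi-\rho\|_N$. Hence, Lemma
\ref{lem.energy} applies with $m=1$, $\psi=g(\rho)$, and $e=0$. As \eqref{4.init} holds
for every $M$, the initial error vanishes in the limit, and we obtain
$\nu_\rho(|\xi(0)-\rho|^2)\le C|\rho|$. We conclude that
$$
  |\Phi_i(\rho)-g_i(\rho)|\le\nu_\rho\big(|h_i-h_i(\rho)|\big)
  \le\Lip(h_i)\,\nu_\rho\big(|\xi(0)-\rho|\big)\le C\kappa|\rho|^{1/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $u$ be as in Lemma \ref{lem.error}. By Lemma \ref{lem.limit}, it is sufficient to
prove \eqref{1.conv} and \eqref{1.loc} along subsequences for which $(\mu_N)$ converges to
a stationary state $\mu$.

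Fix $k\in\Z^d$. Lemma \ref{lem.error} and \eqref{4.fourier} imply that
$$
  \lim_{N\to\infty}\sup_{0\le t\le T}\E\big|\widehat{\xi_t^N}(k)-\widehat u(t,k)\big|^2=0,
$$
where $\widehat u(t,k)$ are the Fourier coefficients of $u(t)$. All discrete Fourier sums
of $\xi_t^N$ are bounded by $N^{-d}|\xi_0^N|_1$, which is bounded in mean square, and
$|\widehat u(t,k)|\le C(1+|k|)$. Expanding $\phi$ in its Fourier series, we obtain
\eqref{1.conv}. In particular, $u$ is nonnegative. Every nonnegative solution to
\eqref{1.cds} also solves the problem with the extension \eqref{4.Phi}, so uniqueness
follows from Lemma \ref{lem.pde}.

To prove \eqref{1.loc}, we extend $\rho\mapsto\nu_\rho(f)$ to a bounded Lipschitz
function $\widetilde f$ on $\R^n$ and make three replacements in the sum over $x$. First,
we replace $f(\tau_x\xi_t^N)$ by its average over $x+Q_m$. Since $\phi$ is uniformly
continuous, the error vanishes as $N\to\infty$. Second, we replace this average by
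$\widetilde f(B_m\xi_t^N(x))$. As $N\to\infty$, the expected error is at most
$$
  C\mu\bigg(\Big|\frac{1}{m^d}\sum_{y\in Q_m}f\circ\tau_y
  -\widetilde f\big(B_m\xi(0)\big)\Big|\bigg),
$$
which tends to zero as $m\to\infty$ by Lemma \ref{lem.mix}. Third, we replace
$B_m\xi_t^N(x)$ by $u^M(t,x/N)$, using Lemma \ref{lem.error}. The resulting Riemann sums
converge to $\int_0^T\int_{\T^d}\phi\widetilde f(u^M)dydt$. Since $u^M\to u$ in
$L^2(0,T;L^2)$, the limit $M\to\infty$ gives \eqref{1.loc}.
\end{proof}

\begin{appendix}
\section{Auxiliary results}

\begin{lemma}[Discrete Sobolev inequality]\label{lem.sob}
For every $\lambda>0$, there is $N_0(\lambda)$ such that
\begin{equation}\label{a.sob}
  2d\,|a(w)-a(z)|^2\le\frac{4\beta}{\sigma}\langle a,Aa\rangle
\end{equation}
for all $N\ge N_0(\lambda)$, all $a\in\R^\Lambda$, and all $w,z\in\Lambda$ whose
positions have graph distance at most $R$. Furthermore, the number $\eps$ in \eqref{1.A}
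satisfies $\lim_{\lambda\to0}\lim_{N\to\infty}\eps=0$.
\end{lemma}

\begin{proof}
The diagonal entries of $A^{-1}$ are Riemann sums, and
$$
  \lim_{N\to\infty}\max_zA^{-1}(z,z)=\gamma(\lambda)
  :=\int_{\T^d}\frac{dp}{\lambda+2\sigma\sum_{j=1}^d(1-\cos2\pi p_j)}.
$$
By dominated convergence, $\lambda\gamma(\lambda)\to0$ as $\lambda\to0$. This proves the
last statement.

Let $d\ge3$. We have $2d\sigma\gamma(\lambda)\le W_d$, where
$W_d=\int_{\T^d}(1-d^{-1}\sum_j\cos2\pi p_j)^{-1}dp$. A mean of $d+1$ numbers is the
average of the means obtained by leaving out one of them. Hence, Jensen's inequality gives
$W_{d+1}\le W_d$. Moreover, $W_3=1.516\ldots<2$ \cite{Wat39}. It follows that
$A^{-1}(z,z)\le1/(d\sigma)$ for large $N$. As $A^{-1}$ has nonnegative entries,
$$
  |a(w)-a(z)|^2\le\big\langle\delta_w-\delta_z,A^{-1}(\delta_w-\delta_z)\big\rangle
  \langle a,Aa\rangle\le\frac{2}{d\sigma}\langle a,Aa\rangle.
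$$
If $n=1$ and $d\le2$, we connect $w$ and $z$ by a path with at most $R$ edges. The
Cauchy--Schwarz inequality gives
$|a(w)-a(z)|^2\le R\langle a,-\Delta a\rangle\le(R/\sigma)\langle a,Aa\rangle$.
\end{proof}

\begin{lemma}[Solvability of the limiting system]\label{lem.pde}
Let $\Phi$ be given by \eqref{4.Phi} and $u^0\in H^{-1}(\T^d;\R^n)$. Then \eqref{1.cds}
has a unique distributional solution in $C^0([0,T];H^{-1})\cap L^2(0,T;L^2)$.
\end{lemma}

\begin{proof}
We use the following special case of \cite[Theorem 4.2.4]{PrRo07}. Let
$V\subset\mathcal H\subset V'$ be a Gelfand triple of separable Hilbert spaces and let
$\mathcal A:V\to V'$ be Lipschitz continuous with
$$
  \langle\mathcal Au-\mathcal Av,u-v\rangle_{V',V}
  \ge c\|u-v\|_V^2-C\|u-v\|_{\mathcal H}^2
$$
for some $c>0$. Then, for $u^0\in\mathcal H$, the problem $u'+\mathcal Au=0$, $u(0)=u^0$
has a unique solution in $C^0([0,T];\mathcal H)\cap L^2(0,T;V)$.

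We choose $V=L^2$ and $\mathcal H=H^{-1}$ with the norm $\|(1-\Delta)^{-1/2}u\|_{L^2}$.
The operator $\mathcal Au=-\Delta\Phi(u)$ is given by
$$
  \langle\mathcal Au,v\rangle_{V',V}
  =\int_{\T^d}\Phi(u)\cdot\big(v-(1-\Delta)^{-1}v\big)dy.
$$
The function $\Phi$ is Lipschitz continuous and satisfies
$(\Phi(a)-\Phi(b))\cdot(a-b)\ge\frac\sigma2|a-b|^2$. By Young's inequality, the
hypotheses hold with $c=\sigma/4$.
\end{proof}
\end{appendix}

\end{document}
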